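# Polynomial-Time Estimation of Counterfactual Mixtures using Learned Stein Operators

Claude

*Autonomous unpublished manuscript*

## Abstract

Counterfactual densities can reveal subgroups that respond differently to a treatment, and energy-based models can describe each subgroup flexibly. However, score-based methods are nearly blind to mixing weights, and their objectives are not convex over mixtures. We prove that every mixture of a fixed number of densities proportional to $\exp(\text{polynomial})$ on $\mathbb R^d$ can be estimated in polynomial time, although computing even the mean of one component is NP-hard. For any $\tau>0$, the total variation error is at most $\mathrm{poly}(d,B)\,n^{-1/2+\tau}$, where $B$ bounds the coefficients and the tails. No separation, minimum weight, log-concavity or initialization is needed. The estimator learns higher-order Stein operators from finitely many moments. It is doubly robust and tolerates misspecification. For distinguishable subgroups, it gives root-$n$, asymptotically normal estimates of their shares and potentials.

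## 1 Introduction

One reason to estimate a counterfactual density is that a treatment may act in several distinct ways. If it helps one part of a population and harms another, the average effect describes neither. The analyst then wants to know how large each subgroup is and how its outcomes are distributed. The natural model for this question is a finite mixture.

For multivariate outcomes, energy-based models are attractive components. They allow skewness, several modes and nonlinear dependence, at the price of an intractable normalizing constant. Martinez-Taboada & Kennedy (2024) introduced these models to counterfactual estimation by minimizing a doubly robust kernel Stein discrepancy. They proved convergence of the discrepancy at a global minimizer, and asymptotic normality at a regular parameter.

Mixtures raise three difficulties that this theory leaves open. The objective is not convex, so a global minimizer may be out of reach. The parameter is irregular when components merge or vanish. Finally, when components overlap little, the score hardly depends on their weights, so a small discrepancy says little about the density. Classical algorithms for mixtures do not fill the gap, because they compute the moments of candidate components, which is intractable here.

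We overcome these difficulties for polynomial potentials. Instead of fitting a score, we learn differential operators that annihilate the density. This is a linear problem, and its solutions annihilate each component separately. We make three contributions. First, we give a polynomial-time algorithm that turns finitely many approximate moments into an estimate of the mixture, with total variation error nearly linear in the moment error. To our knowledge, polynomial-time learnability of this class is new even for two components and fully observed data. Second, we obtain a finite-sample, doubly robust oracle inequality for counterfactual densities. Third, we provide root-$n$ inference for the subgroups, with an application to unmeasured confounding.

## 2 Related Work

Counterfactual densities have been estimated by projection onto normalized models (Kennedy et al., 2023), by Stein discrepancies (Martinez-Taboada & Kennedy, 2024), and by diffusions and flows (Kim, 2026; Dance et al., 2026). These approaches accommodate models that ours does not. Our concern is a guarantee in total variation whose sample size and running time are both polynomial in the dimension.

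Unnormalized models are commonly fitted by score matching or minimum Stein discrepancy (Hyvärinen, 2005; Barp et al., 2019). Wenliang & Kanagawa (2020) describe the blindness of these methods to mixing weights, and Koehler et al. (2022) relate their inefficiency to isoperimetry. For a *single* polynomial potential, score matching has polynomial complexity (Pabbaraju et al., 2023; Smedira et al., 2026). Matsuda & Hyvärinen (2018) fit unnormalized mixtures by a nonconvex contrastive objective. Sood & Shah (2026b) give finite-sample bounds for two pairwise models on a bounded domain with a shared interaction matrix. They require the label sequence to lie in a known set of subexponential size, which excludes independent labels.

Mixtures of a fixed number of Gaussians are learnable in polynomial time (Moitra & Valiant, 2010; Belkin & Sinha, 2010). Those proofs use moments that are polynomial in the parameters, and closure under projection. Both properties fail for general polynomial potentials. We borrow the use of an empty range of scales from Moitra & Valiant. We borrow two further ideas from the Gaussian analysis of Liu & Moitra (2021): products of first-order operators that annihilate exponentials, and polynomial corrections to rough components. Their operators act on a closed-form generating function, whereas ours act on the density.

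Recovering differential equations or potentials from moments goes back at least to Batenkov (2009) and Lasserre & Putinar (2014). Azmoodeh et al. (2022) study the algebra of polynomial Stein operators. Vári-Kakas & Wiedmer (2026) use Stein identities with unknown polynomial coefficients to learn a truncated Gaussian. Our Lemma 2 can be viewed as a quantitative instance of the Jacobson density theorem for the Weyl algebra.

## 3 Background

We observe $n$ independent copies of $(X,A,Y)\sim P$, with covariates $X$, treatment $A\in\{0,1\}$ and outcome $Y\in\mathbb R^d$. The target is the law $Q^1$ of the potential outcome $Y^1$. The identifying conditions are A1) $Y=AY^1+(1-A)Y^0$, A2) $Y^1\perp A\mid X$, and A3) $\pi(X):=P(A=1\mid X)\ge\epsilon>0$.

**Polynomial energy-based models.** Write $|y|=\max_a|y_a|$. For a polynomial $U=\sum_\nu U_\nu y^\nu$, write $\|U\|=\sum_\nu|U_\nu|$. Fix an even $r\ge2$. A *potential* is a polynomial $f$ of degree at most $r$ with $f(0)=0$. If $e^f$ is integrable, let $q_f\propto e^f$ be the resulting density and $\mathbb E_f$ its expectation. For $B\ge1$, our model $\mathcal Q$ consists of the laws $Q$ with density

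$$q=\sum_{i=1}^k w_iq_{f_i},\qquad \|f_i\|\le B,\qquad \mathbb E_{f_i}e^{|Y|/B}\le2. \tag{1}$$

The weights form an arbitrary probability vector, and the potentials may coincide.

This model is computationally difficult already for $k=1$. With $r=8$ and $B=\mathrm{poly}(d)$, approximating the normalizing constant, approximating the mean and sampling are all NP-hard under randomized reductions (Pabbaraju et al., 2023).

**Polynomial Stein operators.** An *operator* is a finite sum $L=\sum_\alpha a_\alpha(y)\partial^\alpha$ with polynomial coefficients. Its adjoint applied to $1$ is the polynomial $L^*1=\sum_\alpha(-1)^{|\alpha|}\partial^\alpha a_\alpha$. Integration by parts gives

$$\langle L\rangle:=\int Lq=\mathbb E_Q[(L^*1)(Y)]. \tag{2}$$

Thus $\langle L\rangle$ is a known linear combination of the moments $\mu_\alpha=\int y^\alpha dQ$. Given estimates $\hat\mu_\alpha$, we denote the same combination of them by $\langle L\rangle_{\hat\mu}$. If $Lq=0$, then $L^*$ is a Stein operator for $Q$, and $\langle y^\gamma L\rangle=0$ for every $\gamma$.

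## 4 Main Results

A one-dimensional example shows why higher-order operators help. Suppose the two potentials are $f_0(y)\pm ty$, with $t\ne0$. The operator $(\partial-f_0')^2-t^2$ annihilates the mixture, whatever its weights. The operator $J=(\partial-f_0'+t)/(2t)$ fixes the first component and annihilates the second. By (2), the first weight equals $\mathbb E_Q[t-f_0'(Y)]/(2t)$. This formula involves no normalizing constant and holds however little the components overlap.

The general procedure uses three explicit constructions, whose closed forms are in Appendix A. Let $G$ be a tuple of potentials.

- The *annihilators* $\mathcal K_D(G)$ are a finite family of operators, each sending $Ue^g$ to zero whenever $g\in G$ and $\deg U\le D$.
- The *extractor* $J_D^\nu(f,G)$, for $f\notin G$, does the same and also sends $Ue^f$ to $U_\nu e^f$.
- The *jet* of $f$ at $z$ is $v_z(f)=(e^{-f}\partial^\alpha e^f)(z)$, indexed by $\alpha\in\mathcal I=\{\alpha:|\alpha|\le r\}$. A polynomial map $\Phi_z$ recovers $f$ from its jet.

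Fix $\tau\in(0,1)$. The constants $m,\ell,M,C_1$ and $b_0>\dots>b_k>0$ below depend only on $(k,r,\tau)$ and are specified in Appendix B.3. We measure how far $L$ is from annihilating the density by

$$\widehat{\mathrm{res}}(L)=\Big(\sum_{|\gamma|\le\ell}\langle y^\gamma L\rangle_{\hat\mu}^2\Big)^{1/2}.$$

**Algorithm 1.** *Input:* estimates $(\hat\mu_\alpha)_{|\alpha|\le m}$, the bound $B$, and a resolution $\xi\in(0,1)$.

1. For each $I\subset\mathcal I$ of size $k+1$, minimize $\widehat{\mathrm{res}}$ over the operators $\sum_{\alpha\in I}a_\alpha\partial^\alpha$ with $\deg a_\alpha\le kr^2$ and unit Euclidean coefficient norm. Call the minimizer $L^I$.
2. Draw $z$ uniformly from $[-1,1]^d$. Let $\Gamma$ have one row $(a_\alpha(z))_{\alpha\in\mathcal I}$ for each $L^I$, with zeros outside $I$. Redraw until every row has norm at least $(2dB)^{-C_1}$.
3. Let $\mathcal W$ be spanned by eigenvectors for the $k$ smallest eigenvalues of $\Gamma^\top\Gamma$. If $|\mathcal I|\le k$, take $\mathcal W=\mathbb R^{\mathcal I}$. Let $\mathcal G$ be the image under $\Phi_z$ of a grid of mesh $\xi$ covering the ball of radius $(2dB)^{C_1}$ in $\mathcal W$.
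4. Choose $G\in\mathcal G^k$ minimizing $\max_{K\in\mathcal K_{rM}(G)}\widehat{\mathrm{res}}(K)$.
5. Set $s=0$. While two entries of $G$ are within $\xi^{b_{s+1}}$ of each other, delete one and increase $s$ by one. Then put $\delta=k\xi^{b_s}$ and subtract $\delta\sum_a y_a^r$ from every entry. Call the resulting entries $g_j$.
6. With $D=r\lceil1/b_s\rceil$ and $J^{j,\nu}=J_D^\nu(g_j,(g_l)_{l\ne j})$, compute
$$\hat\rho_j(y)=\sum_{|\nu|\le D}\langle J^{j,\nu}\rangle_{\hat\mu}\,y^\nu,\qquad \hat w_j=\sum_{|\nu|\le D}\langle y^\nu J^{j,\nu}\rangle_{\hat\mu}.$$
7. Return the law $\hat Q$ with density $\sum_j\omega_j\hat q_j$, where
$$\omega_j\propto\max(\hat w_j,\xi),\qquad \hat q_j\propto\max(\hat\rho_j,\xi)\,e^{g_j}\,\mathbf 1\{|y|\le1/\xi\}.$$

The output is a mixture of at most $k$ energy-based models with explicit weights. Line 1 is an eigenvector computation, and the only search is over a space of dimension at most $k^2$. We count real arithmetic operations and treat eigendecomposition as a polynomial-time primitive.

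**Theorem 1 (Polynomial-time estimation).** *There are $C,c>0$, depending only on $(k,r,\tau)$, such that Algorithm 1 runs in expected time $(2dB/\xi)^C$ and has the following property. For every input and every $Q\in\mathcal Q$, with $\eta=\max_{|\alpha|\le m}|\hat\mu_\alpha-\mu_\alpha|$,*

$$\mathrm{TV}(\hat Q,Q)\le(2dB)^C\,\xi^{-\tau}(\eta+\xi).$$

*Moreover, the Wasserstein distance between the mixing measures, with respect to $\|\cdot\|$, satisfies*

$$W_1\Big(\sum_j\omega_j\delta_{g_j},\ \sum_iw_i\delta_{f_i}\Big)\le(2dB)^C(\xi^c+\xi^{-\tau}\eta).$$

The algorithm does not need to know $\eta$. With empirical moments from $n$ draws and $\xi=1/n$, the expected total variation error is $\mathrm{poly}(d,B)\,n^{-1/2+\tau}$. Taking $\xi=\eta$ shows that two members of $\mathcal Q$ whose moments up to order $m$ agree within $\eta$ are within $\mathrm{poly}(d,B)\,\eta^{1-\tau}$ in total variation.

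The Gaussian case shows what cannot be improved. The rate cannot beat $n^{-1/2}$. The exponent of $d$ must grow with $k$ for statistical query algorithms (Diakonikolas et al., 2017). The rate for the mixing measure must also deteriorate with $k$ (Heinrich & Kahn, 2018), so the density bound cannot come from parameter recovery alone.

We now return to the counterfactual problem. Let $\beta_\alpha(x)=\mathbb E[Y^\alpha\mid A=1,X=x]$, where $Y^\alpha$ is a monomial. Take $n$ even and split the sample into two halves. Define

$$\hat\mu_\alpha=\frac1n\sum_{i=1}^n\Big[\frac{A_i}{\hat\pi(X_i)}\{Y_i^\alpha-\hat\beta_\alpha(X_i)\}+\hat\beta_\alpha(X_i)\Big], \tag{3}$$

where the nuisance functions used on each half are fitted on the other half by the same method. Write $\|\cdot\|_P$ for the $L_2(P)$ norm.

**Theorem 2 (Double robustness).** *Assume A1–A3, $\mathbb Ee^{|Y^1|/B}\le2$ and $\hat\pi\in[\epsilon,1]$. Put*

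$$r_n=\mathbb E\Big[\big(\|\hat\pi-\pi\|_P+n^{-1/2}\big)\max_{|\alpha|\le m}\|\hat\beta_\alpha-\beta_\alpha\|_P\Big].$$

*Then Algorithm 1, applied to (3), satisfies for some $C=C(k,r,\tau)$*

$$\mathbb E\,\mathrm{TV}(\hat Q,Q^1)\le(2dB)^C\xi^{-\tau}\Big[\inf_{Q\in\mathcal Q}\mathrm{TV}(Q,Q^1)+\frac{n^{-1/2}+r_n}{\epsilon}+\xi\Big].$$

If the model is correct and $r_n=O(n^{-1/2})$, the choice $\xi=1/n$ gives the rate $n^{-1/2+\tau}$. If only $r_n\to0$, letting $\xi\to0$ slowly enough gives consistency. The nuisance functions are finitely many scalar regressions, and no conditional density is estimated.

When the subgroups are distinguishable, the factor $\xi^{-\tau}$ disappears. Let $\Psi(\rho)$ be the Taylor polynomial of degree $r$ at the origin of $\log\{\rho/\rho(0)\}$. Put $\hat f_j=g_j+\Psi(\hat\rho_j)$ if $\hat\rho_j(0)>0$, and $\hat f_j=g_j$ otherwise.

**Theorem 3 (Root-$n$ rate and asymptotic normality).** *Let $Q\in\mathcal Q$ have $w_i\ge1/B$ and $\|f_i-f_l\|\ge1/B$ for all $i\ne l$.*

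*(a) There is $C=C(k,r,\tau)$ such that, if $\xi\le(2dB)^{-C}$ and $\eta\le\xi^\tau$, the algorithm returns $k$ components and, after relabelling,*

$$\max_j\big(|\hat w_j-w_j|+\|\hat f_j-f_j\|\big)\le(2dB)^C(\eta+\xi).$$

*(b) Fix $Q$, take $\tau<1/2$ and $\xi=1/n$, and suppose $\sqrt n(\hat\mu-\mu)\overset d\to N(0,\Sigma)$. Let $\theta$ collect the weights and the coefficients of the potentials. Then*

$$\sqrt n(\hat\theta-\theta)\overset d\to N(0,\Xi\Sigma\Xi^\top),$$

*where $\Xi$ is given in (13) and is consistently estimated by substitution.*

For (3), the hypothesis of (b) follows from the usual cross-fitting argument when both nuisance errors are $o_P(1)$ and their product is $o_P(n^{-1/2})$ (Chernozhukov et al., 2018). The separation condition concerns only the coefficients, so the components may overlap almost entirely.

## 5 Examples

**Confining potentials.** Suppose $\|f\|\le B_0$ with $B_0\ge1$, and the part of $f$ of degree $r$ is at most $-|y|^r/B_0$. Then $f(y)\le-|y|^2/(2B_0)$ for $|y|\ge2B_0^2$, and $\int e^f\ge2^de^{-B_0}$. Hence $\mathbb E_fe^{|Y|}\le e^{2B_0^2}+e^{3B_0}d!$. By Jensen's inequality, (1) holds with $B=O(B_0^2+d\log d)$. This covers the family of Pabbaraju et al. (2023) and quartic Markov random fields with arbitrary pairwise interactions.

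**Discrete hidden variables.** If $e^{f(y,h)}$ is a joint model with polynomial potentials in $y$ and $p$ binary hidden units, its visible marginal is a mixture with $k=2^p$. For fixed $p$, and under the bounds in (1), the results apply to Gaussian restricted Boltzmann machines and their higher-degree analogues.

**Unmeasured confounding.** Sood & Shah (2026a) propose handling a hidden confounder by learning a mixture. Let the treatment now be continuous, with $(A,Y)\in\mathbb R^d$, and let an unobserved class $H\in\{1,\dots,k\}$ be the only confounder. If $(A,Y)$ has density $q_{f_i}$ given $H=i$, the counterfactual density at dose $t$ is $\sum_iw_iq_{f_i}(y\mid t)$.

**Corollary 4.** *Apply Algorithm 1 to moments of $(A,Y)$ with $\xi=1/n$, $n\ge3$, under the conditions of Theorem 3(a). Suppose $|t|\le B$ and each $q_{f_i}(\cdot\mid t)$ satisfies the tail bound in (1). Consider the mixture with weights $\omega_j$ and components proportional to $e^{\hat f_j(t,y)}\mathbf 1\{|y|\le B\log n\}$. Its total variation distance to the counterfactual law is at most $\mathrm{poly}(d,B)(\eta+1/n)\log^rn$.*

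## 6 Discussion

For polynomial potentials and a fixed number of components, intractable normalizing constants do not prevent polynomial-time estimation of a mixture at nearly the parametric rate. Since the algorithm uses only moments, the conclusion carries over to any design in which counterfactual moments are estimable, including time-varying treatments.

The result establishes what is possible in polynomial time. Its exponents grow very rapidly with $k$, and we make no claim of practical efficiency. The output describes a distribution but does not provide a sampler. Its components also carry polynomial factors, so it need not belong to $\mathcal Q$. We leave open whether a proper estimator can attain the same rate in polynomial time, whether $\tau$ can be removed without separation, and whether continuous hidden variables can be treated.

## A Closed form of the operators

Write $\nabla_af$ for the $a$-th partial derivative of $f$, acting by multiplication. For an operator $L=\sum_\alpha a_\alpha\partial^\alpha$, put

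$$L_fU=e^{-f}L(Ue^f)=\sum_\alpha a_\alpha(\partial+\nabla f)^\alpha U.$$

This is a polynomial whenever $U$ is, and $(JL)_f=J_fL_f$.

**Annihilators.** Let $G$ have $p\le k$ entries. Set $D_1=D$ and $D_{j+1}=D_j+(r-1)(D_j+1)$. The family $\mathcal K_D(G)$ has one member for each ordering $g_1,\dots,g_p$ of $G$ and each choice of coordinates $a_1,\dots,a_p$, namely

$$K=K_p\cdots K_1,\qquad K_j=(\partial_{a_j}-\nabla_{a_j}g_j)^{D_j+1}.$$

For empty $G$, its only member is the identity.

Let $\deg U\le D$. For any potential $f$, the first $j-1$ factors send $Ue^f$ to $Ve^f$ with $\deg V\le D_j$. Since $(K_j)_{g_j}=\partial_{a_j}^{D_j+1}$, it follows that $K(Ue^{g_j})=0$.

**Extractors.** For $|\gamma|\le D_{p+1}$, put

$$E_\gamma=\sum_{|\kappa|\le D_{p+1}}\frac{(-y)^\kappa}{\gamma!\,\kappa!}(\partial-\nabla f)^{\gamma+\kappa}.$$

Taylor's formula for $\partial^\gamma V$, expanded at $y$ and evaluated at $0$, gives $E_\gamma(Ve^f)=V_\gamma e^f$ whenever $\deg V\le D_{p+1}$.

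Consider the linear map $U\mapsto((K_fU)_\gamma)_{K,\gamma}$ on polynomials of degree at most $D$, where $K$ ranges over $\mathcal K_D(G)$. Lemma 1 shows that it is injective if $f\notin G$. Let $(\lambda_{K,\gamma})$ be row $\nu$ of its Moore–Penrose inverse, and define

$$J_D^\nu(f,G)=\sum_{K,\gamma}\lambda_{K,\gamma}E_\gamma K.$$

**Jets.** For $v\in\mathbb R^{\mathcal I}$, take the Taylor polynomial of degree $r$ at $y=z$ of

$$\log\Big(1+\sum_{1\le|\alpha|\le r}v_\alpha\frac{(y-z)^\alpha}{\alpha!}\Big),$$

and subtract its value at $0$. The result is $\Phi_z(v)$. It is a polynomial of degree at most $r$ in $v$. The numbers $v_z(f)_\alpha/\alpha!$ are the Taylor coefficients of $e^{f(y)-f(z)}$, so $\Phi_z(v_z(f))=f$.

## B Proofs

### B.1 Notation

A *constant* depends only on $(k,r,\tau)$. Put $\Lambda=2dB$, and write $x\lesssim x'$ if $x\le\Lambda^Cx'$ for a constant $C$. An operator has norm $\|L\|=\sum_\alpha\|a_\alpha\|$ and degree $\max_\alpha(|\alpha|+\deg a_\alpha)$. For a multi-index, $|\alpha|$ is the sum of its entries.

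All polynomials and operators below have constant degree, and all potentials have norm $\lesssim1$. In particular, they have $\lesssim1$ coefficients, so the $\ell_1$, $\ell_2$ and $\ell_\infty$ coefficient norms are equivalent up to $\lesssim$. In the lemmas, the quantities $N(D)$, $c(D)$, $\ell(D)$ and the degree bounds depend only on $(k,r,D)$. They do not depend on the powers of $\Lambda$ hidden in the hypotheses.

The product rule and $\|UV\|\le\|U\|\|V\|$ give $\|JL\|\lesssim\|J\|\|L\|$, $\|L^*1\|\lesssim\|L\|$, and

$$\|L_f1\|\lesssim\|L\|,\qquad\|L_f1-L_g1\|\lesssim\|L\|\,\|f-g\|. \tag{4}$$

The tail bound in (1) gives $\mathbb E_{f_i}|U(Y)|\lesssim\|U\|$. It also justifies (2), because a polynomial times $q_{f_i}$ is integrable together with all its derivatives. Hence

$$\langle L\rangle=\sum_iw_i\,\mathbb E_{f_i}[L_{f_i}1],\qquad|\langle L\rangle_{\hat\mu}-\langle L\rangle|\lesssim\eta\|L\|\quad\text{if }\deg L\le m. \tag{5}$$

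We write $\mathrm{res}$ for $\widehat{\mathrm{res}}$ computed with the true moments.

The proof of Theorem 1 uses one external inequality (Carbery & Wright, 2001). If $z$ is uniform on a convex body and $U\ne0$ has degree at most $D\ge1$, then

$$\Pr\{|U(z)|\le t(\mathbb EU^2)^{1/2}\}\le C_*Dt^{1/D}\quad\text{for all }t>0,$$

with $C_*$ universal. On $[-1,1]^d$, expansion in Legendre polynomials gives $(\mathbb EU^2)^{1/2}\gtrsim\|U\|$. Therefore, for a constant $C$,

$$\Pr\{|U(z)|\le\Lambda^{-C}u^D\|U\|\}\le u,\qquad0<u<1. \tag{6}$$

### B.2 Auxiliary lemmas

**Lemma 1.** *There is $N(D)\ge1$ with the following property. If $0<\Delta\le1$ and $\|f-g\|\ge\Delta$ for all $g\in G$, then*

$$\max_{K\in\mathcal K_D(G)}\|K_fU\|\gtrsim\Delta^{N(D)}\|U\|\qquad\text{whenever }\deg U\le D.$$

*Proof.* Since $f-g_j$ has no constant term, $\sum_a\|\nabla_a(f-g_j)\|\ge\Delta$. Choose $a_j$ so that $h_j=\nabla_{a_j}(f-g_j)$ has norm at least $\Delta/d$. Then $K_f$ is a product of a constant number of factors $\partial_{a_j}+h_j$. Put $n_0=D_{k+1}+r$. It suffices to prove, for each such factor and each $U\neq0$ of degree at most $D_{k+1}$, that

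$$\|\partial_aU+hU\|\gtrsim\Delta^{n_0+1}\|U\|. \tag{7}$$

By (6), some $z\in[-1,1]^d$ has $|U(z)|\gtrsim\|U\|$ and $|h(z)|\gtrsim\Delta$. Put $u(t)=U(z+te_a)$ and $v(t)=h(z+te_a)$. Together these polynomials have at most $n_0$ complex roots. For any $T>0$, some $t\in[0,T]$ is at distance at least $T/(2n_0+2)$ from all of them, since the excluded intervals have total length less than $T$.

Each root $\zeta$ satisfies $|\zeta|\le|t-\zeta|+T\le(2n_0+3)|t-\zeta|$. Factoring $u$ and $v$, with $\kappa=(2n_0+3)^{-n_0}$, we get

$$|u(t)|\ge\kappa|u(0)|,\qquad|v(t)|\ge\kappa|v(0)|,\qquad\Big|\frac{u'(t)}{u(t)}\Big|\le\frac{n_0(2n_0+2)}T.$$

Take $T=2n_0(2n_0+2)/(\kappa|v(0)|)\lesssim1/\Delta$. Then

$$|u'(t)+v(t)u(t)|\ge\tfrac12\kappa^2|u(0)v(0)|\gtrsim\Delta\|U\|.$$

The left side is at most $(1+T)^{n_0}\|\partial_aU+hU\|$, which proves (7). ∎

**Lemma 2.** *Under the conditions of Lemma 1, the extractor $J=J_D^\nu(f,G)$ has constant degree and $\|J\|\lesssim\Delta^{-N(D)}$. For $\deg U\le D$,*

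$$J_fU=U_\nu,\qquad J_gU=0\quad(g\in G).$$

*It is symmetric in the entries of $G$ and continuous in $(f,G)$ wherever $f\notin G$.*

*Proof.* By Lemma 1, the linear map used to define $J$ has least singular value $\gtrsim\Delta^{N(D)}$. Its Moore–Penrose inverse is therefore a left inverse of norm $\lesssim\Delta^{-N(D)}$. This gives the norm bound and $J_fU=\sum\lambda_{K,\gamma}(K_fU)_\gamma=U_\nu$. Every $K$ annihilates $Ue^g$, so $J$ does too. Symmetry holds because all orderings are included. Continuity holds because the Moore–Penrose inverse is continuous on injective matrices. ∎

The next lemma is central. An operator that passes finitely many moment tests for the mixture nearly annihilates each component of non-negligible weight, even without separation.

**Lemma 3.** *There are $\ell(D)$ and $c(D)\in(0,1]$ with the following property. Let $\deg L\le D$, $\|L\|\lesssim1$, $w_i>0$ and $0<x<1$. If $|\langle y^\gamma L\rangle|\lesssim xw_i$ for all $|\gamma|\le\ell(D)$, then $\|L_{f_i}1\|\lesssim x^{c(D)}$.*

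*Proof.* Every $L_{f_l}1$ has degree at most $rD$. Put $N=N(rD)$ and

$$\Delta_j=x^{(N+1)^{j-k}},\qquad j=0,\dots,k,$$

so that $\Delta_{j+1}=\Delta_j^{N+1}$ and $\Delta_k=x$. One of the $k$ disjoint intervals $(\Delta_{j+1},\Delta_j]$ contains none of the $k-1$ distances $\|f_l-f_i\|$, $l\ne i$. Fix this $j$. Call $l$ *near* if $\|f_l-f_i\|\le\Delta_{j+1}$, and *far* otherwise. Let $W\ge w_i$ be the total near weight, and let $G$ list the far potentials.

Put $U=L_{f_i}1$ and $J=J_{rD}^\nu(f_i,G)$, so that $\|J\|\lesssim\Delta_j^{-N}$. For far $l$, we have $(JL)_{f_l}1=0$. For near $l$, (4) gives

$$\|(JL)_{f_l}1-U_\nu\|\lesssim\Delta_j^{-N}\Delta_{j+1}=\Delta_j.$$

Hence $|\langle JL\rangle-WU_\nu|\lesssim W\Delta_j$ by (5).

On the other hand, $(JL)^*1=L^*(J^*1)$, so $\langle JL\rangle=\langle(J^*1)L\rangle$. Let $\ell(D)$ bound the degree of $J$. The hypothesis then gives

$$|\langle JL\rangle|\lesssim\Delta_j^{-N}xw_i\le\Delta_jW.$$

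Thus $|U_\nu|\lesssim\Delta_j\le\Delta_0$ for every $\nu$, and we may take $c(D)=(N+1)^{-k}$. ∎

**Lemma 4.** *If $K\in\mathcal K_{rM}(G)$ and $g\in G$, then $\|K_f1\|\lesssim\|f-g\|^M$.*

*Proof.* Put $h=f-g$. Then $F(t)=K_{g+th}1$ is a polynomial in $t$ of constant degree, and its coefficient of $t^j$ has norm $\lesssim\|h\|^j$. Also $F(t)=e^{-th}K_g(e^{th})$, and $K_g(h^j)=0$ for $j<M$. So the coefficients with $j<M$ vanish. Set $t=1$ and use $\|h\|\lesssim1$. ∎

### B.3 Proof of Theorem 1

We choose the constants in the following order. Put

$$\sigma=\tau/4,\qquad c_1=c(kr^2+r),\qquad M=\lceil1/(\sigma c_1)\rceil.$$

Let $D'$ bound the degrees of the operators in $\mathcal K_{rM}(G)$. Put $c_2=c(D')$ and $\ell=\max\{\ell(kr^2+r),\ell(D')\}$. Define

$$b_0=\frac{\sigma c_2}{2N(rM)},\qquad M_s=\lceil1/b_s\rceil,\qquad b_{s+1}=\min\Big\{\frac{b_s}2,\frac\sigma{N(rM_s)}\Big\}.$$

Let $m$ bound the degrees of all operators at which the algorithm can evaluate $\langle\cdot\rangle_{\hat\mu}$. The constant $C_1$ is chosen in step 1.

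We may assume $\xi\le\Lambda^{-C_0}$ for any fixed constant $C_0$. Otherwise both error bounds are trivial after enlarging $C$, since all potentials involved have norm $\lesssim1$.

Put $\bar\eta=\eta+\xi$. Call component $i$ *heavy* if $w_i\ge\bar\eta\xi^{-\sigma}$, and *very heavy* if $w_i\ge\bar\eta\xi^{-2\sigma}$. The argument has three steps.

1. Every heavy $f_i$ is within distance $\lesssim\xi^{\sigma c_1}$ of the list $\mathcal G$.
2. Every very heavy $f_i$ is within $\xi^{b_0}$ of an entry of the tuple chosen in line 4.
3. The polynomial corrections give $\mathrm{TV}(\hat Q,Q)\lesssim\bar\eta\xi^{-3\sigma}$.

**Details of step 1.** Fix $I$. The $k\times(k+1)$ matrix with entries $(\partial^\alpha)_{f_i}1$, $\alpha\in I$, consists of polynomials of degree at most $r^2$. By Cramer's rule, it has a nonzero polynomial kernel vector of degree at most $kr^2$. Thus some operator allowed in line 1 annihilates every component. By (5) and minimality, $\mathrm{res}(L^I)\lesssim\eta$. Lemma 3 with $x=\xi^\sigma$ gives $\|L^I_{f_i}1\|\lesssim\xi^{\sigma c_1}$ for heavy $i$. Evaluating at $z$, we obtain

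$$\|\Gamma v_z(f_i)\|_2\lesssim\xi^{\sigma c_1}. \tag{8}$$

There are $\lesssim1$ sets $I$, and each $L^I$ has a coefficient polynomial of norm $\gtrsim1$. By (6) and a union bound, each draw in line 2 succeeds with probability at least $1/2$ once $C_1$ is large. We also take $C_1$ large enough that $\|v_z(f)\|_2\le\Lambda^{C_1}$ whenever $\|f\|\le B$.

Suppose $|\mathcal I|>k$. We claim that the $(k+1)$-th smallest eigenvalue of $\Gamma^\top\Gamma$ is $\gtrsim1$. Let $O$ be any $|\mathcal I|\times(k+1)$ matrix with orthonormal columns, and let $O_I$ be its submatrix with rows in $I$. The Cauchy–Binet formula gives $\sum_I\det(O_I)^2=1$, so $|\det O_I|\gtrsim1$ for some $I$. All singular values of $O_I$ are at most one, so the smallest is $\gtrsim1$. Row $I$ of $\Gamma$ is supported on $I$ and has norm $\gtrsim1$. Hence $\|\Gamma O\|_{\mathrm{op}}\gtrsim1$, and the Courant–Fischer theorem proves the claim.

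By (8), each heavy jet is therefore within distance $\lesssim\xi^{\sigma c_1}$ of $\mathcal W$. This also holds trivially if $|\mathcal I|\le k$. Its projection lies in the ball covered by the grid. The map $\Phi_z$ is bounded and Lipschitz, with bounds $\lesssim1$, on balls of radius $\lesssim1$. This proves step 1.

The list has $\lesssim\xi^{-k}$ elements, so line 4 examines $\lesssim\xi^{-k^2}$ tuples. All other computations involve $\lesssim1$ matrices of size $\lesssim1$. This gives the running time.

**Details of step 2.** By step 1, some $G^\circ\in\mathcal G^k$ contains an approximation to every heavy potential. Let $K\in\mathcal K_{rM}(G^\circ)$. Lemma 4 gives $\|K_{f_i}1\|\lesssim\xi$ for heavy $i$. The other components have total weight at most $k\bar\eta\xi^{-\sigma}$. By (4) and (5), $\widehat{\mathrm{res}}(K)\lesssim\bar\eta\xi^{-\sigma}$. By minimality and (5) again, the chosen tuple satisfies

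$$\mathrm{res}(K)\lesssim\bar\eta\xi^{-\sigma}\qquad\text{for all }K\in\mathcal K_{rM}(G).$$

For very heavy $i$, Lemma 3 gives $\|K_{f_i}1\|\lesssim\xi^{\sigma c_2}$ for all these $K$. Put $\Delta=\min\{1,\min_{g\in G}\|f_i-g\|\}$. Lemma 1 with $U=1$ yields $\Delta\lesssim\xi^{2b_0}$. For large $C_0$, this implies $\Delta\le\xi^{b_0}<1$.

**Details of step 3.** Line 5 stops with $s\le k-1$. Before the shift, every very heavy $f_i$ is within $\sum_{l\le s}\xi^{b_l}\le\delta$ of a remaining entry. Assign $i$ to one such entry $j(i)$. The remaining entries are more than $\xi^{b_{s+1}}$ apart, and the shift preserves their differences. By Lemma 2 and the choice of $b_{s+1}$,

$$\|J^{j,\nu}\|\lesssim\xi^{-\sigma}. \tag{9}$$

For very heavy $i$, put $h_i=f_i-g_{j(i)}+\delta$. Since $r$ is even, $|y^\alpha|\le1+\sum_ay_a^r$ for $|\alpha|\le r$. The shift therefore ensures that

$$h_i\ge0\ \text{ on }\mathbb R^d,\qquad\|h_i\|\lesssim\delta.$$

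In particular, $e^{g_{j(i)}}$ is integrable, and

$$q_{f_i}=\chi_ie^{h_i}q_{g_{j(i)}},\qquad\chi_i=\mathbb E_{f_i}e^{-h_i}.$$

Jensen's inequality gives $\chi_i\in[1/2,1]$ for large $C_0$. Thus $q_{g_{j(i)}}\le2q_{f_i}$, so this density also has moments $\lesssim1$ of every constant order.

Define polynomials and nonnegative functions

$$\rho_j=\sum_{i:\,j(i)=j}w_i\chi_i\sum_{l<M_s}\frac{h_i^l}{l!},\qquad p_j=\rho_jq_{g_j},$$

and put $\bar w_j=\int p_j$. If no component is assigned to $j$, set $\rho_j=p_j=0$. In that case $e^{g_j}$ need not be integrable.

Let $R=q-\sum_jp_j$. For $h\ge0$, we have $0\le e^h-\sum_{l<M_s}h^l/l!\le h^{M_s}e^h$. Hence

$$0\le R\le\sum_{i\text{ not very heavy}}w_iq_{f_i}+\sum_{i\text{ very heavy}}w_ih_i^{M_s}q_{f_i}. \tag{10}$$

Since $\delta^{M_s}\lesssim\xi$, it follows that

$$\int|U|R\lesssim\bar\eta\xi^{-2\sigma}\|U\|. \tag{11}$$

Lemma 2 gives $J^{j,\nu}\sum_lp_l=(\rho_j)_\nu q_{g_j}$, read as zero for unassigned $j$. Integrating by parts,

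$$\langle J^{j,\nu}\rangle=(\rho_j)_\nu+\int\big((J^{j,\nu})^*1\big)R,$$

$$\sum_\nu\langle y^\nu J^{j,\nu}\rangle=\bar w_j+\sum_\nu\int\big((y^\nu J^{j,\nu})^*1\big)R.$$

These identities recover the normalized quantities $\rho_j$ and $\bar w_j$ without computing a normalizing constant. Combining them with (5), (9) and (11),

$$\|\hat\rho_j-\rho_j\|+|\hat w_j-\bar w_j|\lesssim\varepsilon_*:=\bar\eta\xi^{-3\sigma}. \tag{12}$$

We have $\bar w_j\ge0$ and $0\le1-\sum_j\bar w_j=\int R\lesssim\varepsilon_*$. Thresholding and normalizing the weights therefore gives $\sum_j|\omega_j-\bar w_j|\lesssim\varepsilon_*$.

For assigned $j$, put $\tilde p_j=\max(\hat\rho_j,\xi)q_{g_j}\mathbf 1\{|y|\le1/\xi\}$. Since $\rho_j\ge0$ and $p_j\le q$,

$$\|\tilde p_j-p_j\|_{L^1}\le\mathbb E_{g_j}|\hat\rho_j-\rho_j|+\xi+Q(|Y|>1/\xi)\lesssim\varepsilon_*.$$

As $\hat q_j=\tilde p_j/\int\tilde p_j$, we have $\|\bar w_j\hat q_j-p_j\|_{L^1}\le2\|\tilde p_j-p_j\|_{L^1}$. For unassigned $j$, both $\bar w_j\hat q_j$ and $p_j$ vanish. Consequently,

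$$2\,\mathrm{TV}(\hat Q,Q)\le\sum_j|\omega_j-\bar w_j|+\sum_j\|\bar w_j\hat q_j-p_j\|_{L^1}+\int R\lesssim\varepsilon_*.$$

Finally, the same Taylor bound shows that $\bar w_j$ differs from $\sum_{i:j(i)=j}w_i$ by $\lesssim\xi$. Move each very heavy atom $f_i$ to $g_{j(i)}$, a distance $\lesssim\xi^{b_k}$. What remains is mass $\lesssim\varepsilon_*$, to be moved a distance $\lesssim1$. This proves the Wasserstein bound with $c=\min(b_k,1-\tau)$. ∎

### B.4 Proof of Theorem 2

Let $\mu^1_\alpha$ be the moments of $Q^1$, and condition on a training half. By A1–A3, a summand of (3) from the other half has bias

$$\mathbb E\big[(\pi/\hat\pi-1)(\beta_\alpha-\hat\beta_\alpha)\big].$$

Its absolute value is at most $\epsilon^{-1}\|\hat\pi-\pi\|_P\|\hat\beta_\alpha-\beta_\alpha\|_P$. The $L_2$ norm of the summand is at most $\epsilon^{-1}\{2\|(Y^1)^\alpha\|_P+\|\hat\beta_\alpha-\beta_\alpha\|_P\}$. The $n/2$ summands are conditionally independent. Summing over both halves and all $\alpha$,

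$$\mathbb E\max_{|\alpha|\le m}|\hat\mu_\alpha-\mu_\alpha^1|\lesssim\epsilon^{-1}(n^{-1/2}+r_n).$$

Fix $Q\in\mathcal Q$, with moments $\mu_\alpha$. Split each moment at $|y|=\xi^{-\sigma/m}$. Markov's inequality, with a sufficiently high constant moment, shows that the outer parts are $\lesssim\xi$ under both laws. Hence

$$|\mu_\alpha^1-\mu_\alpha|\lesssim\xi^{-\sigma}\mathrm{TV}(Q,Q^1)+\xi.$$

Appendix B.3 shows that $\mathrm{TV}(\hat Q,Q)\lesssim\xi^{-3\sigma}(\eta+\xi)$. Insert the last two displays, use $4\sigma=\tau$ and the triangle inequality, and take the infimum over $Q$. ∎

### B.5 Proof of Theorem 3

**Part (a).** For large $C$, we have $\bar\eta\xi^{-2\sigma}\le2\xi^{2\sigma}\le1/B$, so all components are very heavy. By step 2, the $k$ entries of $G$ are then in bijection with the $f_i$. They are at mutual distance at least $1/(2B)>\xi^{b_1}$. No entry is deleted, and we label them so that $j(i)=i$.

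Lemma 2 with $\Delta=1/(2B)$ improves (9) to $\|J^{j,\nu}\|\lesssim1$. The first sum in (10) is empty, so (11) improves to $\int|U|R\lesssim\xi\|U\|$. The derivation of (12) now gives

$$\|\hat\rho_j-\rho_j\|+|\hat w_j-w_j|\lesssim\eta+\xi.$$

The coefficients of $\rho_j$ differ from the Taylor coefficients of $w_j\chi_je^{h_j}$ by at most $\sum_{l\ge M_0}\|h_j\|^l/l!\lesssim\xi$. Also $\Psi(w_j\chi_je^{h_j})=f_j-g_j$.

The map $\Psi$ is a polynomial in the ratios $\rho_\nu/\rho(0)$, $|\nu|\le r$. It is therefore Lipschitz with bound $\lesssim1$ where these coefficients are $\lesssim1$ and $\rho(0)\ge1/(4B)$. We have $\rho_j(0)\ge w_j\chi_j\ge1/(2B)$, and hence $\hat\rho_j(0)\ge1/(4B)$ for large $C$. Thus $\|\Psi(\rho_j)-(f_j-g_j)\|\lesssim\xi$ and $\|\Psi(\hat\rho_j)-\Psi(\rho_j)\|\lesssim\eta+\xi$, which proves (a).

**Part (b).** Since $\eta=O_P(n^{-1/2})$ and $\tau<1/2$, the conditions of (a) hold with probability tending to one. On that event, the bounds above give

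$$\langle J^{j,\nu}\rangle=(\rho_j)_\nu+O(1/n),\qquad\sum_\nu\langle y^\nu J^{j,\nu}\rangle=w_j+O(1/n),$$

and $g_j+\Psi(\rho_j)=f_j+O(1/n)$.

Moreover, $g_j\to f_j$ in probability, and $\rho_j$ converges in probability to the constant polynomial $w_j$. By the continuity in Lemma 2, $J^{j,\nu}$ converges in probability to

$$J_*^{j,\nu}=J_{rM_0}^\nu\big(f_j,(f_l)_{l\ne j}\big).$$

The derivative of $\Psi$ at the constant $w_j$ is $V\mapsto w_j^{-1}\sum_{1\le|\nu|\le r}V_\nu y^\nu$. Writing $e=\hat\mu-\mu$, we conclude that

$$\begin{aligned}\hat w_j-w_j&=\sum_{|\nu|\le rM_0}\langle y^\nu J_*^{j,\nu}\rangle_e+o_P(n^{-1/2}),\\ (\hat f_j-f_j)_\nu&=w_j^{-1}\langle J_*^{j,\nu}\rangle_e+o_P(n^{-1/2}),\qquad1\le|\nu|\le r.\end{aligned} \tag{13}$$

The leading terms define the linear map $e\mapsto\Xi e$, and Slutsky's theorem gives the limit. Replacing $J_*^{j,\nu}$ by $J^{j,\nu}$ and $w_j$ by $\hat w_j$ estimates $\Xi$ consistently. ∎

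### B.6 Proof of Corollary 4

Restricting $q_{f_j}(\cdot\mid t)$ to $|y|\le B\log n$ changes it by at most $2/n$ in total variation. On that set,

$$|\hat f_j(t,y)-f_j(t,y)|\le u_j:=\|\hat f_j-f_j\|(B\log n)^r.$$

The two normalized densities on the set have ratio at least $e^{-2u_j}$, so their total variation distance is at most $2u_j$. Theorem 3(a) gives $u_j\lesssim(\eta+1/n)\log^rn$ and $\sum_j|\omega_j-w_j|\lesssim\eta+1/n$. Summing these errors proves the claim. ∎
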